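\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\meas}{meas}
\newcommand{\E}{\mathbf{E}}
\newcommand{\EQ}{\mathbf{E}_{\mathbf{Q}}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}

\title[Hurwitz zeta-function with algebraic parameter]
{The frequency of approximation by the Hurwitz zeta-function with algebraic parameter}
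\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be any irrational parameter, algebraic or not, and let $1/2<\sigma<1$. We prove that $\zeta(\sigma+it,\alpha)$ lies within $\epsilon$ of a given complex number for a set of $t$ of lower density $\gg\epsilon^2$. We also prove a quantitative form of Gonek's universality conjecture. The approximating shifts have lower density at least $\exp(-\epsilon^{-\beta})$ for every $\beta$ above an explicit ratio of harmonic measures, and for algebraic $\alpha$ this bound holds from height $\exp(\epsilon^{-C})$ on. The exponent is optimal in the class of irrational parameters. Finally, we show that large values are much more frequent for quadratic integers than for transcendental parameters.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
Throughout, $s=\sigma+it$ and $0<\alpha<1$. The Hurwitz zeta-function $\zeta(s,\alpha)$ is the meromorphic continuation of $\sum_{n\ge0}(n+\alpha)^{-s}$. Write $D$ for the strip $1/2<\sigma<1$. For a compact set $K\subset D$ and a continuous function $f$ on $K$, put
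\[
\nu_T(K,f,\epsilon)=\frac1T\meas\left\{\tau\in[0,T]~\middle|~\|\zeta(\cdot+i\tau,\alpha)-f\|_K<\epsilon\right\},
\]
where $\|\cdot\|_K$ is the supremum norm. Suppose that $K$ has connected complement and that $f$ is holomorphic in its interior. Bagchi \cite{Ba} and Gonek \cite{Go} proved that $\liminf_{T\to\infty}\nu_T>0$ if $\alpha$ is transcendental, or rational and different from $1/2$. Gonek conjectured the same for algebraic irrational $\alpha$. The obstacle is that the numbers $n+\alpha$ may then be multiplicatively dependent.

Mine \cite{Mi1} described the limiting distribution of $\zeta(\sigma+it,\alpha)$ for algebraic $\alpha$ by a random series. For given $\sigma\in(1/2,1)$, $z_0\in\mathbb{C}$ and $\epsilon>0$, he deduced that $|\zeta(\sigma+it,\alpha)-z_0|<\epsilon$ holds on a set of positive lower density for all but finitely many $\alpha$ in certain infinite families \cite[Theorem 1.3]{Mi1}. In \cite{Mi2} he obtained a corresponding result for functions. The exceptions depend on the target and on $\epsilon$, so these theorems do not give denseness for any single $\alpha$. Our first result has no exceptions and gives the right order in $\epsilon$.

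\begin{theorem}\label{thm:1}
Let $\alpha$ be irrational, $1/2<\sigma<1$ and $\mu>1/(1-\sigma)$. There is a constant $C=C(\alpha,\sigma,\mu)$ such that
\[
\liminf_{T\to\infty}\frac1T\meas\left\{t\in[0,T]~\middle|~|\zeta(\sigma+it,\alpha)-z_0|<\epsilon\right\}\ge\epsilon^2\exp\big(-C(1+|z_0|)^{\mu}\big)
\]
for all $z_0\in\mathbb{C}$ and $0<\epsilon\le1$.
\end{theorem}

Thus the limit measure dominates a measure with an everywhere positive continuous density. By Lebesgue's differentiation theorem, the order $\epsilon^2$ is exact for almost every $z_0$.

We turn to functions. Call a non-empty compact set $K\subset D$ \emph{regular} if its complement is connected and regular for the Dirichlet problem. Discs, rectangles and segments are examples. Let $\omega_K$ and $\omega_{1/2}$ be the harmonic measures in $D\setminus K$ of $\partial K$ and of the line $\sigma=1/2$. The quotient
\[
b_K(s)=2\omega_K(s)/\omega_{1/2}(s)
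\]
extends continuously to $\overline{D}\setminus K$, is positive on the line $\sigma=1$, and tends to $0$ as $|t|\to\infty$; see Section \ref{sec:6.1}. For an open set $U$ with $K\subset U\subset D$, define
\[
\beta(K,U)=\max_{s\in\overline{D}\setminus U}b_K(s).
\]

\begin{theorem}\label{thm:2}
Let $\alpha$ be irrational, let $K$ be regular, let $f$ be holomorphic on $U$, and let $\beta>\beta(K,U)$. Then, for all sufficiently small $\epsilon>0$,
\begin{equation}\label{eq:main}
\nu_T(K,f,\epsilon)\ge\exp(-\epsilon^{-\beta})
\end{equation}
for all large $T$. If $\alpha$ is algebraic, then \eqref{eq:main} holds for all $T\ge\exp(\epsilon^{-C})$, where $C$ depends only on $K$, $U$ and $\beta$.
\end{theorem}

Theorem \ref{thm:2} contains Gonek's conjecture: approximate the target by a polynomial using Mergelyan's theorem, and enlarge $K$ to a rectangle. The exponent is optimal in the following sense.

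\begin{theorem}\label{thm:3}
Let $K$ be regular, let $f$ be a rational function without poles on $K$, and let $U$ be $D$ with the poles of $f$ removed. Let $0<\beta<\beta(K,U)$ and $0<a<1/2$. For every sufficiently small $\epsilon>0$, we have
\[
\limsup_{T\to\infty}\nu_T(K,f,\epsilon)\le\exp(-\epsilon^{-\beta})
\]
for all irrational $\alpha\in[a,1-a]$, apart from a finite set of algebraic numbers which may depend on $\epsilon$.
\end{theorem}

The exponent $1/(1-\sigma)$ in Theorem \ref{thm:1} is also optimal in the class of irrational parameters. Indeed, for transcendental $\alpha$ and large $V$,
\begin{equation}\label{eq:tail}
\limsup_{T\to\infty}\frac1T\meas\left\{t\in[0,T]~\middle|~|\zeta(\sigma+it,\alpha)|>V\right\}\le\exp(-cV^{1/(1-\sigma)})
\end{equation}
with some $c>0$. One might expect each algebraic irrational parameter to obey the same law. This is false.

\begin{theorem}\label{thm:4}
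There is an absolute constant $c_1>0$ such that, for every quadratic algebraic integer $\alpha\in(0,1)$, every $1/2<\sigma<1$ and all large $V$,
\[
\liminf_{T\to\infty}\frac1T\meas\left\{t\in[0,T]~\middle|~\RE\zeta(\sigma+it,\alpha)>V\right\}\ge\exp(-V^{(1-c_1)/(1-\sigma)}).
\]
\end{theorem}

\begin{remark}
We do not determine the true exponents for any individual algebraic $\alpha$. The upper bounds above apply whenever the numbers $n+\alpha$ are multiplicatively independent. Lowering either exponent for every algebraic irrational $\alpha$ would therefore show that these numbers are always dependent. This is a question of Drungilas and Dubickas \cite{DD} which is open in general. Andersson \cite{An} related it to smooth values of polynomials, and such values are also behind Theorem \ref{thm:4}.
\end{remark}

\begin{remark}
Sourmelidis and Steuding \cite{SS} proved an effective weak universality theorem for algebraic parameters. It also has finitely many exceptions, and it requires $\sigma$ to be close to $1$. A solution of Gonek's conjecture was announced in \cite{Note}, but later work such as \cite{Mi2,Na} treats the conjecture as open. For the Riemann zeta-function, Garunk\v{s}tis \cite{Ga} obtained a bound of the shape \eqref{eq:main} on a small disc, and Lamzouri, Lester and Radziwi{\l}{\l} \cite{LLR} obtained a rate of convergence in $T$.
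\end{remark}

\subsection*{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:2} recalls the random model of \cite{Mi1,Mi2}.
\item Section \ref{sec:3} constructs large sets $S$ of integers $n$ for which the numbers $n+\alpha$ have private prime ideal factors. The idea is due to Cassels \cite{Ca}, but we need more precise factorizations.
\item Section \ref{sec:4} is the core of the paper. We bias the terms indexed by $S$ with a Riesz product, and show by counting multiplicative relations that the other terms still cancel. Relations of bounded length were counted in \cite{HSW}; here the length is unbounded.
\item Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:5} and \ref{sec:6}, by rotating the biased terms and using a fixed point theorem. Theorems \ref{thm:3} and \ref{thm:4} and the bound \eqref{eq:tail} are proved in Section \ref{sec:7}.
\end{itemize}
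From now on $\alpha$ is irrational and $x_n=n+\alpha$. Constants may depend on $\alpha$ and on the other fixed data, unless we say otherwise.

\section{Random characters and the limit theorem}\label{sec:2}
Let $\Gamma$ be the discrete multiplicative group generated by the $x_n$, $n\ge0$. Let $\PP$ be the Haar probability measure on its character group $\widehat\Gamma$. For $X\in\widehat\Gamma$, the expectation $\E[X(\gamma)]$ is $1$ if $\gamma=1$ and $0$ otherwise. So for algebraic $\alpha$, the $X(x_n)$ have the same joint law as the variables of \cite[Theorem 1.1]{Mi1}. Put
\[
\zeta_M(s,X)=\sum_{x_n<M}X(x_n)x_n^{-s},\qquad X_\tau(\gamma)=\gamma^{-i\tau}.
\]
The $X(x_n)$ are orthonormal. Hence $\zeta(s,X)=\lim_{k\to\infty}\zeta_{2^k}(s,X)$ exists almost surely, locally uniformly in $D$. The next lemma is standard; compare \cite[Theorem 3.1]{Mi2}.

\begin{lemma}\label{lem:limit}
Let $K\subset D$ be compact. There is $c>0$ such that, for $2\le M\le T$,
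\begin{gather}
\E\big[\|\zeta(\cdot,X)-\zeta_M(\cdot,X)\|_K^2\big]\ll M^{-c},\label{eq:ms1}\\
\frac1T\int_0^T\|\zeta(\cdot+i\tau,\alpha)-\zeta_M(\cdot,X_\tau)\|_K^2\,d\tau\ll M^{-c}.\label{eq:ms2}
\end{gather}
The bound \eqref{eq:ms1} is uniform in $\alpha$. If $\tau$ is uniform on $[0,T]$, then $\zeta(\cdot+i\tau,\alpha)$ converges in law in $C(K)$ to $\zeta(\cdot,X)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
By the mean value inequality it suffices to prove the two bounds pointwise, uniformly on a neighbourhood of $K$. The first follows from orthonormality. For the second, use
\[
\zeta(s,\alpha)=\sum_{n\le T}x_n^{-s}+\frac{T^{1-s}}{s-1}+O(T^{-\sigma})\qquad(2\pi\le|t|\le\pi T)
\]
from \cite[p.~78]{KV}, and the mean value theorem \cite[Corollary 2]{MV}. They give $O(M^{1-2\sigma})$, and bounded $\tau$ contribute no more. Finally, the average of $X_\tau(\gamma)$ over $[0,T]$ tends to $\E[X(\gamma)]$, so $X_\tau$ is equidistributed in $\widehat\Gamma$. With the two bounds this gives the convergence in law.
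\end{proof}

\section{Integers with private prime ideals}\label{sec:3}
Let $\alpha$ be algebraic of degree $d\ge2$. Let $\mathcal{O}$ be the ring of integers of $\mathbb{Q}(\alpha)$, and let $\fd=\{\theta\in\mathcal{O}\mid\theta\alpha\in\mathcal{O}\}$. The ideals $\fa_n=x_n\fd$ are integral and coprime to $\fd$, and $\Nm\fa_n\asymp(n+1)^d$.

\begin{lemma}\label{lem:class}
There is an integer $\iota\ge1$ with the following property. If $\fb\mid\fa_n$, then all $m$ with $\fb\mid\fa_m$ are congruent to $n$ modulo an integer $q$ such that $\Nm\fb/q$ is a divisor of $\iota$.
\end{lemma}

\begin{proof}
Let $\fb\cap\mathbb{Z}=q\mathbb{Z}$. If $\fb\mid\fa_m$, then $(m-n)\fd\subset\fb$, so $q\mid m-n$ since $\fb$ is coprime to $\fd$. Fix a positive integer $a\in\fd$ and put $\iota=[\mathcal{O}:\mathbb{Z}[a\alpha]]$. As $an+a\alpha\in\fb$, the image of $\mathbb{Z}[a\alpha]$ in $\mathcal{O}/\fb$ equals that of $\mathbb{Z}$. It has order $q$, and its index divides $\iota$.
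\end{proof}

Fix a small $c_0>0$. For $n\ge1$, let $\fb_n$ be the largest divisor of $\fa_n$ all of whose prime factors have norm at least $c_0n$. Call $n$ \emph{good} if $\fb_n\ne\mathcal{O}$ and one of the following holds:
\begin{itemize}
\item[(i)] $\Nm\fb_n\ge c_0n^2$;
\item[(ii)] $d=2$ and $\fa_n=\fb_n\fq_n\fc_n$, where $\fq_n$ is a prime ideal and $\Nm\fc_n\le1/c_0$.
\end{itemize}

For $d=2$ we use Iwaniec's theorem \cite{Iw}, whose proof for general polynomials is given by Lemke Oliver \cite{LO}. \emph{Let $G\in\mathbb{Z}[k]$ be an irreducible quadratic with positive leading coefficient, odd constant term and no fixed prime divisor. Then, for large $x$, there are $\gg_G x/\log x$ positive integers $k\le x$ for which $G(k)$ has at most two prime factors, counted with multiplicity.}

\begin{lemma}\label{lem:good}
If $c_0$ is small enough, there are $\gg x/\log x$ good integers $n\le x$ for all large $x$.
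\end{lemma}

\begin{proof}
For $d\ge3$ we use Chebyshev's argument. We have $\sum_{n\le x}\log\Nm\fa_n=dx\log x+O(x)$. By Lemma \ref{lem:class}, the prime ideals of norm at most $x$ contribute at most
\[
x\sum_{\Nm\fp\le x}\frac{\log\Nm\fp}{\Nm\fp}+O(x)+O\Big(\sum_{\Nm\fp\le x}\log x\Big)=x\log x+O(x).
\]
Hence $\sum_{n\le x}\log\Nm\fb_n\ge2x\log x-Cx$, with $C$ independent of $c_0\le1$. Each term is $O(\log x)$, so $\gg x/\log x$ terms exceed $2\log x-C-1$. These $n$ satisfy (i).

Let $d=2$. By Gauss's lemma, $\Nm\fa_n=P(n)$ for large $n$, where $P$ is a primitive irreducible quadratic. Let $2^e\,\|\,P(0)$ and $G(k)=2^{-e}P(2^{e+1}k)$. The values of $G$ are odd, and no odd prime divides all of them. By Iwaniec's theorem, for $\gg x/\log x$ integers $n\le x$ the ideal $\fa_n$ is the product of an ideal of norm $2^e$ and one or two prime ideals. The larger prime has norm $\gg n$. For large $n$, we get (ii) if there is a second prime of norm below $c_0n$, and (i) otherwise.
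\end{proof}

A set $S$ of good integers is \emph{admissible} if $\fb_n$ is coprime to $\fa_{n'}$ for all distinct $n,n'\in S$. For transcendental $\alpha$, we call every positive integer good and every set of them admissible. In both cases the $x_n$ with $n\in S$ are multiplicatively independent.

\begin{lemma}\label{lem:thin}
Fix $B>1$ and let $N$ be large. Let $T_1,\dots,T_J$, with $J\le(\log N)^2$, be disjoint sets of good integers in $[N,N^B]$, each of size at least $N^{1/2}$. There are subsets $S_i\subset T_i$ whose union is admissible, such that $|S_i|\ge|T_i|/(\log N)^4$ and $4$ divides $|S_i|$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is algebraic. For $n'\le N^B$, the ideal $\fa_{n'}$ has $O(1)$ prime factors $\fp$ of norm at least $c_0N$. Since $\fp\mid\fb_n$ forces $n\le\Nm\fp/c_0$, each of them divides $\fb_n$ for $O(1)$ values of $n$, by Lemma \ref{lem:class}. So $\fa_{n'}$ has a common factor with $\fb_n$ for $O(1)$ values $n\ge N$.

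Select the elements of the $T_i$ independently with probability $p=(\log N)^{-3}$. Delete a selected $n'$ if $\fa_{n'}$ has a common factor with $\fb_n$ for another selected $n$. By the inequalities of Chebyshev and Markov, with probability $1-O(p)$ at least $p|T_i|/2$ elements of $T_i$ are selected and at most $p|T_i|/4$ are deleted. Since $Jp\to0$, this happens for all $i$ in some outcome. Finally discard at most three elements from each set.
\end{proof}

\section{A weighted expectation}\label{sec:4}
Fix $B>1$ and $\lambda>0$, and let $N$ be large in terms of $\alpha$, $B$ and $\lambda$. Let $S\subset[N,N^B]$ be admissible. Take real numbers $\delta_n$, $\delta$, $A$ with
\[
0\le\delta_n\le\delta\le1/2,\qquad n\delta_n^2\le A\qquad(n\in S),
\]
and put $\delta_m=0$ for $m\notin S$. The implied constants in this section depend only on $\alpha$, $B$ and $\lambda$. Define the Riesz product
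\[
\rho(X)=\prod_{n\in S}\big(1+2\delta_n\RE X(x_n)\big)
\]
and the probability measure $\mathbf{Q}=\rho\PP$. Under $\mathbf{Q}$, the variables $X(x_n)$, $n\in S$, are independent with means $\delta_n$. Moreover
\begin{equation}\label{eq:rho}
\E[\rho^2]\le\exp\Big(2\sum_{n\in S}\delta_n^2\Big).
\end{equation}
For $I\subset S$, write $x_I$, $\delta_I$, $\fa_I$, $\fb_I$ for the corresponding products over $n\in I$. Then $\EQ[X(\gamma)]=\delta_I\delta_{I'}$ if $\gamma=x_I/x_{I'}$ with disjoint $I,I'\subset S$, and $\EQ[X(\gamma)]=0$ for all other $\gamma$.

\subsection{Counting relations}
For $0\le m\le x$, where $x\ge1$, the ideal $\fa_m$ has at most
\[
k_x=C\log(2x)/\log N
\]
prime factors of norm at least $c_0N$, counted with multiplicity. A factor of the form $(N^{o(1)})^{k_x}$, or one bounded by a power of $\log 2x$, is $O(x^{\lambda'})$ for any fixed $\lambda'>0$ once $N$ is large. We call such factors \emph{negligible}. The number of divisors of an ideal of norm $\ll x^{O(1)}$ is negligible in the same sense.

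\begin{proposition}\label{prop:count}
For all $x\ge1$,
\[
\sum_{\substack{0\le m,m'\le x\\ m,m'\notin S}}\EQ[X(x_m/x_{m'})]\ll x^{1+\lambda}\big(1+\delta\min\{A,\delta^2x\}\big).
\]
\end{proposition}

\begin{proof}
For transcendental $\alpha$ only $m=m'$ contributes, so let $\alpha$ be algebraic. We must sum $\delta_I\delta_{I'}$ over the solutions of
\begin{equation}\label{eq:rel}
x_m/x_I=x_{m'}/x_{I'}
\end{equation}
with disjoint $I,I'\subset S$. Admissibility gives $\fb_I\mid\fa_m$ and $\fb_{I'}\mid\fa_{m'}$. Thus $|I|\le k_x$, and $m$ determines $I$ up to $2^{k_x}$ choices. The same holds for $m'$ and $I'$. In particular, the solutions with $I$ or $I'$ empty contribute $O(x2^{k_x})$.

If $I=\{n\}$ and $I'=\{n'\}$, the irrationality of $\alpha$ gives $m+n'=m'+n$ and $mn'=m'n$. Then $m=n\in S$, which is excluded. The remaining solutions have $I,I'$ non-empty and $|I|+|I'|\ge3$. They contribute $O(\delta^3x^2)$ trivially, and it remains to bound their contribution by $O(\delta Ax^{1+\lambda})$.

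For a fractional ideal $\fr$, let $R_k(\fr)$ be the sum of $\delta_I$ over the pairs $(m,I)$ with $m\le x$, $|I|=k$, $\fb_I\mid\fa_m$ and $\fa_m/\fa_I=\fr$. All $\fa_n$ are coprime to $\fd$, so \eqref{eq:rel} implies $\fa_m/\fa_I=\fa_{m'}/\fa_{I'}$. By the Cauchy--Schwarz inequality, it suffices to prove
\begin{equation}\label{eq:Rk}
\sum_\fr R_k(\fr)^2\ll\delta^{2k-2}Ax^{1+\lambda}\qquad(1\le k\le k_x).
\end{equation}

Given $(m,I)$, write $\fr=\fg/\fh$ in lowest terms. As $\fh\mid\fa_I/\fb_I$, we may fix a factorization $\fh=\prod_{n\in I}\fh_n$ with $\fh_n\mid\fa_n/\fb_n$. With $\ff_n=\fa_n/\fh_n$ we have
\[
\fa_m=\fg\prod_{n\in I}\ff_n,\qquad\fb_n\mid\ff_n.
\]
Call $n\in I$ \emph{tied} if (i) fails and $\fq_n\mid\fh_n$. Then
\begin{equation}\label{eq:tied}
\Nm\ff_n\asymp n^2/\Nm\fq_n\gg n\quad\text{if $n$ is tied},\qquad\Nm\ff_n\gg n^2\quad\text{otherwise}.
\end{equation}
List $I$ as $n_1,\dots,n_k$, with the tied elements first, arranged according to a fixed ordering of the prime ideals $\fq_n$. Let $G$, $N_i$, $F_i$ be the largest powers of $2$ not exceeding $\Nm\fg$, $n_i$, $\Nm\ff_{n_i}$, respectively. The \emph{shape} of $(m,I)$ consists of these numbers and the number of tied elements.

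The number of shapes is negligible. The list of the $\fq_{n_i}$ for tied $n_i$ is determined by its product. This product divides $\fh$, and $\Nm\fh\le\Nm\fa_I\le(\Nm\fb_I)^{d+1}\ll x^{d(d+1)}$. Hence, for each $\fr$, only negligibly many shapes and lists occur. We apply the Cauchy--Schwarz inequality again. Up to a negligible factor, the left side of \eqref{eq:Rk} is at most the sum of $\delta_I\delta_{I'}$ over the pairs $(m,I)$, $(m',I')$ which have one fixed shape, the same $\fg$ and the same list. Here $I$ and $I'$ need no longer be disjoint. We always have $\delta_I\delta_{I'}\le\delta^{2k-2}A$.

If $G>x$, choose $(m,I)$ in $O(x2^{k_x})$ ways. This determines $\fg$. By Lemma \ref{lem:class} there are $O(1)$ choices of $m'$, and then at most $2^{k_x}$ choices of $I'$. This is acceptable.

If $G\le x$, let $r\le k$ be maximal with $Q=GF_1\cdots F_r\le x$. We make the following choices in turn.
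\begin{itemize}
\item Choose $\fg$ in $O(G)$ ways.
\item For each $i\le r$, choose $(n_i,n_i')$ in $O(F_i)$ ways. For untied elements this follows from $N_i^2\ll F_i$. For tied elements there are $N_i$ choices of $n_i$. Then $\fq_{n_i}\mid\fa_{n_i'}$ leaves $O(F_i/N_i)$ choices of $n_i'$, by Lemma \ref{lem:class} and \eqref{eq:tied}.
\item For each $i\le r$, choose $\ff_{n_i}\mid\fa_{n_i}$ and $\ff_{n_i'}\mid\fa_{n_i'}$ in $N^{o(1)}$ ways.
\item A divisor of $\fa_m$ of norm at least $Q$ is now known. Choose $m$ in $O(x/Q)$ ways, and $I$ in at most $2^{k_x}$ ways.
\end{itemize}
So far the number of choices is $x$ times a negligible factor. If $r=k$, then $\fa_{m'}$ is known, and so is $m'$ up to $O(1)$ choices. If $r<k$, choose $n'_{r+1}$ and $\ff_{n'_{r+1}}$ in $N_{r+1}N^{o(1)}$ ways. We then know a divisor of $\fa_{m'}$ of norm greater than $x$, which leaves $O(1)$ choices of $m'$ and at most $2^{k_x}$ of $I'$. The extra factor $N_{r+1}$ is cancelled by the weight, since
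\[
\delta_I\delta_{I'}\le\delta^{2k-2}\delta_{n_{r+1}}\delta_{n'_{r+1}}\le\delta^{2k-2}A/N_{r+1}.
\]
This proves \eqref{eq:Rk}.
\end{proof}

\subsection{Rotations}
Suppose that $S$ is the disjoint union of $S_1,\dots,S_J$, where $J\le(\log N)^2$ and $4$ divides each $|S_i|$. There are homomorphisms $e_n:\Gamma\to\mathbb{Q}$, for $n\in S$, with $e_n(x_n)=1$ and $e_n(x_{n'})=0$ for the other $n'\in S$. For transcendental $\alpha$, let $e_n(\gamma)$ be the exponent of $x_n$ in $\gamma$. For algebraic $\alpha$, choose a prime $\fp\mid\fb_n$ and let $e_n=\ord_\fp/\ord_\fp(x_n)$. Note that $1\le\ord_\fp(x_n)\le d$.

Let $\mathbb{D}$ be the disc $|z|\le1/2$, and let $\xi\in\mathbb{D}^J$. Write $\xi_i=a+b\sqrt{-1}$, and cut $S_i$ into groups of four consecutive elements. Assign to the elements $n$ of each group, in order, the angles
\[
\theta_n(\xi)=\arccos a,\quad-\arccos a,\quad\arcsin b,\quad\pi-\arcsin b.
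\]
These are Lipschitz functions of $\xi$. Define a character of $\Gamma$ by
\[
\chi_\xi(\gamma)=\exp\Big(\sqrt{-1}\sum_{n\in S}\theta_n(\xi)e_n(\gamma)\Big).
\]
For a function of $\xi$, let $\|\cdot\|_*$ be its supremum plus its Lipschitz constant for the maximum norm. The values $\chi_\xi(x_n)$ on each group add up to $2\xi_i$. Hence, for any function $p$ with total variation $\operatorname{Var}p$ along $S_i$,
\begin{equation}\label{eq:inter}
\Big\|\sum_{n\in S_i}\chi_\xi(x_n)p(n)-\frac{\xi_i}2\sum_{n\in S_i}p(n)\Big\|_*\ll\operatorname{Var}p.
\end{equation}

\begin{proposition}\label{prop:sup}
For $x\ge1$ and complex numbers $|b_m|\le1$,
\[
\EQ\Big[\Big\|\sum_{0\le m\le x}b_m\big(X(x_m)-\delta_m\big)\chi_\xi(x_m)\Big\|_*^2\Big]\ll x^{1+\lambda}\big(1+\delta\min\{A,\delta^2x\}\big).
\]
\end{proposition}

\begin{proof}
As $m$ varies in $[0,x]$, at most $(4dJ+1)^{k_x}$ different functions $\xi\mapsto\chi_\xi(x_m)$ occur, and each has norm $O(1+k_x)$. (Take $d=1$ for transcendental $\alpha$.) Group the terms according to this function and according to whether $m\in S$. By the Cauchy--Schwarz inequality, the left side is at most a negligible factor times the sum, over the groups, of $\EQ[|\sum b_m(X(x_m)-\delta_m)|^2]$. The groups inside $S$ contribute $O(x)$ by independence. For the others, use Proposition \ref{prop:count} with $\lambda/2$, noting that its terms are non-negative.
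\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:5}
Fix $0<\eta<(1-\sigma)/2$ with $\mu(1-\sigma-2\eta)\ge1$, and fix $0<\lambda<\min\{\eta/4,2\sigma-1\}$. Let $M=C(1+|z_0|)^\mu$ with $C$ large. Lemmas \ref{lem:good} and \ref{lem:thin} give an admissible set $S\subset[M^{1/2},M]$ with $|S|\ge M/(\log M)^6$ and $4$ dividing $|S|$. We use Section \ref{sec:4} with $J=1$, $\delta_n=\delta=M^{-\eta}$ and $A=\delta^2M$. Put
\[
W=\frac\delta2\sum_{n\in S}x_n^{-\sigma}\ge\frac{\delta M^{1-\sigma}}{(\log M)^7}\ge4(1+|z_0|),
\]
and write $\zeta(\sigma,X\chi_\xi)=W\xi+E_X(\xi)$. Apply \eqref{eq:inter} to the terms $\delta_m\chi_\xi(x_m)x_m^{-\sigma}$, and Proposition \ref{prop:sup} to the rest in dyadic ranges. This gives
\begin{align*}
\EQ[\|E_X\|_*]&\ll\sum_{x=2^k\ge1}x^{(1+\lambda)/2-\sigma}\big(1+\delta^{3/2}\min\{M,x\}^{1/2}\big)\\
&\ll1+\delta^{3/2}M^{1-\sigma+\lambda}=o(W).
\end{align*}
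So the event $\mathcal{G}=\{\|E_X\|_*\le W/4\}$ has $\mathbf{Q}(\mathcal{G})\ge1/2$. By \eqref{eq:rho} and the Cauchy--Schwarz inequality, $\PP(\mathcal{G})\ge\frac14\exp(-2\delta^2M)$.

For $X\in\mathcal{G}$, the map $\xi\mapsto(z_0-E_X(\xi))/W$ is a contraction of $\mathbb{D}$. At its fixed point $\xi_0$ we have $\zeta(\sigma,X\chi_{\xi_0})=z_0$. Therefore $|\zeta(\sigma,X\chi_\xi)-z_0|<\epsilon$ whenever $|\xi-\xi_0|<\epsilon/(2W)$. These $\xi$ form a subset of $\mathbb{D}$ of area $\gg\epsilon^2/W^2$. Since $\PP$ is invariant under multiplication by $\chi_\xi$, Fubini's theorem gives
\[
\PP\big(|\zeta(\sigma,X)-z_0|<\epsilon\big)\gg\epsilon^2W^{-2}\exp(-2\delta^2M).
\]
The left side is thus at least $\epsilon^2e^{-M}$ if $C$ is large. Lemma \ref{lem:limit} and the portmanteau theorem finish the proof. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:6}
We put
\[
L=\log(1/\epsilon),\qquad y=\epsilon^{-\beta},\qquad\kappa(x)=\min\{1,(y/x)^{1/2}\}.
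\]
The number $\epsilon$ is sufficiently small, and $o(1)$ refers to $\epsilon\to0$.

\subsection{Approximation by Mellin integrals}\label{sec:6.1}
By reflection and Hopf's lemma, $\omega_K/(1-\sigma)$ and $\omega_{1/2}/(1-\sigma)$ extend continuously to the line $\sigma=1$ and are positive there. For large $|t|$, the bounded harmonic functions $\omega_K$ and $2(1-\sigma)-\omega_{1/2}$ vanish on both sides of the strip. By their sine expansions they are $O((1-\sigma)e^{-2\pi|t|})$. This proves the properties of $b_K$ stated in Section \ref{sec:1}. Define
\begin{equation}\label{eq:u}
u_\beta=\tfrac12\beta\omega_{1/2}-\omega_K=\tfrac12\omega_{1/2}\,(\beta-b_K)\quad\text{on }D\setminus K,\qquad u_\beta=-1\quad\text{on }K.
\end{equation}
This function is continuous on $\overline{D}$ and has boundary values $\beta(1-\sigma)$.

For a compact set $K'$, let $\mathcal{H}(K')$ be the Banach space of continuous functions on $K'$ that are holomorphic in its interior. The next proof uses the classical method of rational interpolation through Hermite's formula; see \cite{Wa}.

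\begin{lemma}\label{lem:mellin}
Let $\beta>\beta(K,U)$. There are a compact set $K'\subset U$, containing $K$ in its interior, and $\eta\in(0,\beta)$ with the following property. For small $\epsilon$ and $N=\epsilon^{-\eta}$, there is a linear map $h\mapsto a_h$ from $\mathcal{H}(K')$ to continuous functions on $[N,\infty)$ such that
\[
|a_h(x)|\le\epsilon^{2\eta}\kappa(x)\|h\|_{K'},\qquad\Big\|h-\int_N^\infty a_h(x)x^{-s}\,dx\Big\|_K\le\epsilon^{1+2\eta}\|h\|_{K'}.
\]
\end{lemma}

\begin{proof}
The set $K\cup\{b_K\ge\beta\}$ is a compact subset of $U$. Let $K'\subset U$ be a finite union of closed squares of a grid which contains this set in its interior. By \eqref{eq:u}, we have $u_\beta\ge4\eta$ on $\partial K'$ for some $\eta\in(0,\beta)$.

Since $u_\beta\ge-1$, with equality on $K$, the function $u_\beta$ is subharmonic in $D$. So $\beta(1-\sigma)-u_\beta$ is bounded, superharmonic, harmonic off $K$ and zero on $\partial D$. By the Riesz decomposition, it equals $\int g(s,z)\,d\mathfrak{m}(z)$ for a finite positive measure $\mathfrak{m}$ on $K$. Here
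\[
g(s,z)=-\log|\varphi_z(s)|,\qquad\varphi_z(s)=\frac{\sin\pi(s-z)}{\sin\pi(s+\overline{z}-1)},
\]
is the Green function of $D$. Choose points $s_1,\dots,s_r\in K$, depending on $\epsilon$, such that the measure with mass $1/L$ at each $s_j$ tends weakly to $\mathfrak{m}$. Put
\[
\Phi(s)=e^{s^2}y^{1-s}\prod_{j=1}^r\varphi_{s_j}(s).
\]
Then $|\Phi(s)|\ll y^{1-\sigma}e^{-t^2}$ on $\overline{D}$. Weak convergence gives $|\Phi|\ge\epsilon^{-4\eta+o(1)}$ on $\partial K'$. Since $g$ is lower semicontinuous, it also gives $\|\Phi\|_K\le\epsilon^{1-o(1)}$.

Let $h\in\mathcal{H}(K')$ have norm at most $1$. Let $\Pi_h$ be the sum of the principal parts of $h/\Phi$ at the points $s_j$. The function $G_h=\Phi\Pi_h$ is holomorphic on $\overline{D}$, and
\[
\frac{\Phi(s)}{2\pi i}\int_{\partial K'}\frac{h(z)\,dz}{\Phi(z)(z-s)}=\begin{cases}h(s)-G_h(s)&(s\in K),\\-G_h(s)&(s\in\overline{D}\setminus K').\end{cases}
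\]
Hence $\|h-G_h\|_K\le\epsilon^{1+3\eta}$, and $|G_h(s)|\le\epsilon^{4\eta-o(1)}y^{1-\sigma}e^{-t^2}$ on $\partial D$. Define
\[
a_h^0(x)=\frac1{2\pi i}\int_{(3/4)}G_h(s)x^{s-1}\,ds\qquad(x>0).
\]
Moving the line to $\sigma=1$ and to $\sigma=1/2$ gives $|a_h^0(x)|\le\epsilon^{3\eta}\kappa(x)$. By Mellin inversion, $G_h(s)=\int_0^\infty a_h^0(x)x^{-s}\,dx$ in $D$.

It remains to remove the range $x<N$. The operator $\mathcal{T}h(s)=\int_0^Na_h^0(x)x^{-s}\,dx$ on $\mathcal{H}(K')$ has norm $O(\epsilon^{3\eta}N^{1/2})$, which is at most $1/2$. Put $h_1=(1-\mathcal{T})^{-1}h$ and $a_h=a_{h_1}^0$. Then $\|h_1\|_{K'}\le2$ and
\[
h-\int_N^\infty a_h(x)x^{-s}\,dx=h_1-G_{h_1}.
\]
The lemma follows.
\end{proof}

\subsection{A system of moment equations}
Keep $K'$, $\eta$, $N$ as in Lemma \ref{lem:mellin}, and let $\sigma_0=\min_{s\in K'}\RE s$. Put $\delta=\epsilon^{\eta/4}$ and $M=N^B$. We fix $B\ge2$, and then $0<\lambda\le\sigma_0-1/2$, so that
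\begin{equation}\label{eq:par}
yM^{1/2-\sigma_0}\le\epsilon^8,\qquad M^\lambda\le\delta^{-1/8}.
\end{equation}
In particular $M\ge1/\epsilon$. The number $B$ depends only on $K$, $U$ and $\beta$. Split $[N,M)$ into $\lceil L^{1/2}\rceil$ blocks $[M_j,M_{j+1})$, where $M_j=Ne^{j\ell}$ and $\ell\asymp L^{1/2}$. Put
\[
r=\lceil L^{1/4}\rceil,\qquad r'=\lceil L^{3/4}(\log L)^{-1/2}\rceil,\qquad R=rr'\asymp L(\log L)^{-1/2}.
\]

\begin{lemma}\label{lem:nodes}
There are disjoint sets $S_{j,1},\dots,S_{j,R}$ of integers $n$ with $x_n$ in the $j$-th block, and real polynomials $p_{j,1},\dots,p_{j,R}$ of degree less than $R$, with the following properties.
\begin{itemize}
\item[(a)] The union $S$ of all the $S_{j,i}$ is an admissible subset of $[N,M]$. Each $|S_{j,i}|$ is divisible by $4$ and at least $M_jL^{-8}$.
\item[(b)] The average of $p_{j,i}(\log x_n)$ over $n\in S_{j,i'}$ is $1$ if $i'=i$, and $0$ otherwise.
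\item[(c)] $|p_{j,i}(\log x)|\le\epsilon^{-o(1)}$ for $M_j\le x\le M_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut $[\log M_j,\log M_{j+1})$ into $2r$ equal parts, and keep the even-numbered ones. Each part has length $\asymp L^{1/4}$. If a part ends at $\log x$, then by Lemma \ref{lem:good} it contains $\log x_n$ for at least $x/L^2$ good $n$. Divide these $n$ into $2r'$ consecutive runs of equal size, discarding fewer than $2r'$ of them, and keep every second run. The runs have size at least $x/L^3$, so the kept runs are at least $L^{-3}$ apart on the logarithmic scale. In total there are $O(L^{3/2})$ kept runs. Lemma \ref{lem:thin} turns them into sets satisfying (a).

Fix $j$, and let $p$ be a real polynomial of degree less than $R$. Its average over $S_{j,i}$ equals $p(v_i)$ for some $v_i$ in the convex hull of the corresponding $\log x_n$. Kept parts which are $k$ places apart have distance at least $k\ell/(2r)$. Also $a!\,b!\ge(r-1)!/2^{r-1}$ when $a+b=r-1$. Therefore
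\[
\prod_{i'\ne i}|v_i-v_{i'}|\ge L^{-3r'}(\ell/C)^{R-r'}
\]
with an absolute constant $C$. So the Lagrange basis polynomials for the points $v_i$ are bounded on the block by $(\ell L^3)^{r'}C^R=\epsilon^{-o(1)}$. Thus $|p|$ is bounded on the block by $\epsilon^{-o(1)}$ times the largest modulus of its $R$ averages. Hence the averages form a basis of the dual space, and the polynomials dual to them satisfy (b) and (c).
\end{proof}

For $X\in\widehat\Gamma$, put $h_X=f-\zeta_N(\cdot,X)$. Then $\|h_X\|_{K'}\ll N^{1/2}$, so $|a_{h_X}(x)|\le\epsilon^\eta\kappa(x)$. Define
\[
\Lambda_{j,i}(X)=\sum_{M_j\le x_m<M_{j+1}}X(x_m)p_{j,i}(\log x_m)-\int_{M_j}^{M_{j+1}}a_{h_X}(x)p_{j,i}(\log x)\,dx.
\]
This is an affine function of the $X(x_m)$ with $x_m<M$. The moduli of its coefficients add up to at most $M^2$. Let $J=O(L^{3/2})$ be the number of pairs $(j,i)$.

\begin{lemma}\label{lem:det}
If $|\Lambda_{j,i}(X)|\le\epsilon^2$ for all $j,i$, then $\|\zeta_M(\cdot,X)-f\|_K\le\epsilon/2$.
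\end{lemma}

\begin{proof}
By Lemma \ref{lem:mellin} and \eqref{eq:par}, for $s\in K$ we have
\[
\zeta_M(s,X)-f(s)=\sum_{N\le x_m<M}X(x_m)x_m^{-s}-\int_N^Ma_{h_X}(x)x^{-s}\,dx+o(\epsilon).
\]
On the $j$-th block, replace $x^{-s}$ by its Taylor polynomial in $\log x$ of degree $R-1$ about $\log M_j$. The error is at most $(C\ell)^Re^{C\ell}/R!$, which is smaller than any fixed power of $\epsilon$. By (b), the Taylor polynomial is a combination of the $p_{j,i}$ whose coefficients are its averages over the $S_{j,i}$. These have modulus at most $2$. So the right side is at most $2J\epsilon^2+o(\epsilon)$ in modulus.
\end{proof}

We now apply Section \ref{sec:4} to the sets $S_{j,i}$, with
\[
\delta_n=\delta\kappa(M_j)\quad(n\in S_{j,i}),\qquad A=e^\ell\delta^2y\le y.
\]
Note that $\sum_n\delta_n^2\le Le^\ell\delta^2y=o(y)$.

\begin{lemma}\label{lem:solve}
There is an event $\mathcal{G}$ with $\mathbf{Q}(\mathcal{G})\ge1/2$ such that, for each $X\in\mathcal{G}$, some $\xi\in\mathbb{D}^J$ satisfies $\Lambda_{j,i}(X\chi_\xi)=0$ for all $j,i$.
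\end{lemma}

\begin{proof}
Put $H_j=M_j\kappa(M_j)$. Then $H_j\ge N=\delta^{-4}$ and $M_j^{1/2}\le\delta^2H_j$. Also put
\[
W_{j,i}=\tfrac12\delta\kappa(M_j)|S_{j,i}|\ge\tfrac12\delta H_jL^{-8}.
\]
In the sum defining $\Lambda_{j,i}(X\chi_\xi)$, write $X(x_m)=\delta_m+(X(x_m)-\delta_m)$. By \eqref{eq:inter}, (b) and (c), the terms with $\delta_m$ give $W_{j,i}\xi_{j,i}+O(\epsilon^{-o(1)})$. Here we use that the variation of $p_{j,i}$ on the block is at most $2R$ times its maximum modulus.

By Proposition \ref{prop:sup} and \eqref{eq:par}, the supremum over $\xi$ of the modulus of the remaining sum has $\mathbf{Q}$-mean at most
\[
\epsilon^{-o(1)}M^\lambda\big(M_j^{1/2}+\delta^{3/2}H_j\big)\le\epsilon^{-o(1)}\delta^{11/8}H_j.
\]
By Markov's inequality, these suprema are at most $\delta^{5/4}H_j$ for all $j,i$ on an event $\mathcal{G}$ with $\mathbf{Q}(\mathcal{G})\ge1/2$. The integral in $\Lambda_{j,i}$ is at most $\epsilon^{-o(1)}\delta^4H_j$ for every character. Hence, for $X\in\mathcal{G}$,
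\[
|\Lambda_{j,i}(X\chi_\xi)-W_{j,i}\xi_{j,i}|\le W_{j,i}/2\qquad(\xi\in\mathbb{D}^J).
\]
So the continuous map $\xi\mapsto(\xi_{j,i}-\Lambda_{j,i}(X\chi_\xi)/W_{j,i})_{j,i}$ sends $\mathbb{D}^J$ into itself. Brouwer's theorem gives a fixed point.
\end{proof}

\subsection{Completion of the proof}
To pass to a finite height $T$, we construct a non-negative trigonometric polynomial weight, in the spirit of the resonance method \cite{So}. Put $M'=\exp(M^3)$ and
\[
\mathcal{E}(X)=\sum_{j,i}|\Lambda_{j,i}(X)|^2+\iint_{K'}|\zeta_{M'}(s,X)-\zeta_M(s,X)|^2\,d\sigma\,dt.
\]

\begin{lemma}\label{lem:weight}
There is a trigonometric polynomial $w\ge0$ on $\widehat\Gamma$ with
\[
\E[w]=1,\qquad\E[w^2]\le e^{o(y)},\qquad\sup w\le e^{O(M^2)},\qquad\E[w\mathcal{E}]\ll\epsilon^7.
\]
Its frequencies are products of at most $k=\lceil M^{16}\rceil$ factors $x_m^{\pm1}$ with $x_m<M$.
\end{lemma}

\begin{proof}
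The functions $\xi\mapsto\Lambda_{j,i}(X\chi_\xi)$ have Lipschitz constants $O(M^2)$. Take an $\epsilon^5M^{-2}$-net $\mathcal{C}$ of $\mathbb{D}^J$ with $|\mathcal{C}|\le\exp(O(L^{5/2}))$. For $X\in\mathcal{G}$, let $\xi(X)$ be the first point of $\mathcal{C}$ at which all $|\Lambda_{j,i}(X\chi_\xi)|\le\epsilon^4$. It exists by Lemma \ref{lem:solve}.

Let $X$ have the law $\mathbf{Q}$ conditioned on $\mathcal{G}$. Then $X\chi_{\xi(X)}$ has a density $\phi$ with respect to $\PP$, and $\phi\le2\sum_{\xi\in\mathcal{C}}\rho(\,\cdot\,\chi_\xi^{-1})$. By \eqref{eq:rho}, $\E[\phi^2]\le4|\mathcal{C}|^2\,\E[\rho^2]\le e^{o(y)}$.

Next we smooth $\phi$. Let $\Delta(Z)\in[0,1]$ be the average of $|Z(x_m)-1|^2/4$ over $x_m<M$, and put $V=(1-\Delta)^k/\E[(1-\Delta)^k]$. The pigeonhole principle gives
\[
\PP(\Delta\le M^{-14}/2)\ge\exp(-O(M\log M)).
\]
It follows that $\sup V\le e^{O(M^2)}$ and $\E[V\mathbf{1}_{\Delta>M^{-14}}]\le e^{-M}$. So if $Z$ has density $V$, then $|Z(x_m)-1|\le M^{-6}$ for all $x_m<M$, except with probability at most $e^{-M}$.

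Take $Z$ independent of $X$, and let $w=\phi*V$ be the density of $X\chi_{\xi(X)}Z$. Only the bound for $\E[w\mathcal{E}]$ remains to be checked. The first term of $\mathcal{E}$ contributes $O(J\epsilon^8+JM^4e^{-M})$. For the second, fix $Z$ and $s\in K'$. Apply Proposition \ref{prop:sup} in dyadic ranges, absorbing $Z(x_m)$ into the coefficients and noting that $\delta_m=0$ for $x_m\ge M$. By Minkowski's inequality and \eqref{eq:par},
\[
\EQ\Big[\sup_\xi\Big|\sum_{M\le x_m<M'}(X\chi_\xi Z)(x_m)x_m^{-s}\Big|^2\Big]\ll yM^{1-2\sigma_0+\lambda}\le\epsilon^8.
\]
Conditioning on $\mathcal{G}$ costs at most a factor $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The functions $w$, $w^2$ and $w\mathcal{E}$ are trigonometric polynomials. Their averages over $X_\tau$, $0\le\tau\le T$, are therefore within $\epsilon^7$ of their expectations for large $T$.

For algebraic $\alpha$, it suffices here that $T\ge\exp(M^{20})$. Indeed, each frequency is a quotient $\gamma=P_1/P_2$ of products of at most $2k+2$ numbers $x_m<M'$. There are $\exp(O(M^{19}))$ frequencies, and the coefficients are at most $\exp(O(M^3))$. If $\gamma\ne1$, clearing denominators in $P_1-P_2$ and taking the norm shows that $|\log\gamma|\ge\exp(-O(M^{19}))$. The average of $X_\tau(\gamma)$ is at most $2/(T|\log\gamma|)$ in modulus, and the claim follows.

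Take such a $T\ge M'$, and put $\mathcal{R}(\tau)=\|\zeta(\cdot+i\tau,\alpha)-\zeta_{M'}(\cdot,X_\tau)\|_K^2$. By \eqref{eq:ms2} and Lemma \ref{lem:weight},
\[
\frac1T\int_0^Tw(X_\tau)\big(\mathcal{E}(X_\tau)+\mathcal{R}(\tau)\big)\,d\tau\ll\epsilon^7+e^{O(M^2)}e^{-cM^3}\ll\epsilon^7.
\]
So the set $\mathcal{S}$ of $\tau\in[0,T]$ with $\mathcal{E}(X_\tau)+\mathcal{R}(\tau)\le\epsilon^4$ satisfies $\int_{\mathcal{S}}w(X_\tau)\,d\tau\ge T/2$. The Cauchy--Schwarz inequality gives
\[
\meas\mathcal{S}\ge\frac{T}{8\,\E[w^2]}\ge Te^{-y}.
\]
For $\tau\in\mathcal{S}$, Lemma \ref{lem:det} and the mean value inequality give
\[
\|\zeta(\cdot+i\tau,\alpha)-f\|_K\le\epsilon/2+O(\epsilon^2)<\epsilon.
\]
This proves the theorem, with $C=20B\eta$.
\end{proof}

\section{Optimality of the exponents}\label{sec:7}

\subsection{Independent coefficients}
Let $F_\alpha(s)=\sum_{n\ge0}Y_n(n+\alpha)^{-s}$, where the $Y_n$ are independent and uniform on the unit circle. If the $x_n$ are multiplicatively independent, then $F_\alpha$ has the law of $\zeta(\cdot,X)$.

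To prove \eqref{eq:tail}, split this series at $n=c'V^{1/(1-\sigma)}$ with a small $c'>0$. The initial part is at most $V/2$ in modulus. Hoeffding's inequality bounds the probability that the rest exceeds $V/2$ by $\exp(-cV^{1/(1-\sigma)})$. Now apply Lemma \ref{lem:limit}.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Fix $\beta<\beta'<\beta(K,U)$, and put $y=\epsilon^{-\beta'}$ and $L=\log(1/\epsilon)$. We first show that, for small $\epsilon$,
\begin{equation}\label{eq:ind}
\PP(\|F_\alpha-f\|_K\le\epsilon)\le e^{-y}\qquad\text{for all }\alpha\in[a,1-a].
\end{equation}
Let $\Omega$ be the rectangle $1/2+1/L\le\sigma\le3$, $|t|\le L$. The series $y^{s-1/2}\sum_{n>y}Y_nx_n^{-s}$ has variance $O(L)$ within distance $1/(2L)$ of $\Omega$, so its $2k$-th moment there is at most $(CkL)^k$. By the mean value inequality, the $2k$-th moment of its supremum on $\Omega$ is $O(L^3(CkL)^k)$. Take $k=\lceil y\rceil$. Outside an event of probability $e^{-y}$, the supremum is at most $Ly^{1/2}$. Estimating the terms $n\le y$ trivially, we then have
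\begin{equation}\label{eq:growth}
|F_\alpha(s)|\ll Ly^{\max\{1-\sigma,0\}}\qquad(s\in\Omega),
\end{equation}
uniformly in $\alpha$.

If \eqref{eq:ind} fails for a sequence $\epsilon\to0$, we obtain realizations $F^\epsilon$, with varying $\alpha$, which satisfy \eqref{eq:growth} and $\|F^\epsilon-f\|_K\le\epsilon$. Pass to a subsequence along which $\alpha$ and every $Y_n$ converge. Then $F^\epsilon$ converges on $\sigma>1$ to a series $F$. This series grows exponentially as $\sigma\to\infty$, so $F\ne f$.

Let $q$ be the denominator of $f$ in lowest terms. On $1/2<\sigma<3$, let $u$ be the upper semicontinuous regularization of
\[
\limsup_{\epsilon\to0}L^{-1}\log|q(F^\epsilon-f)|.
\]
By the Brelot--Cartan theorem \cite[Section 3.4]{Ra}, $u$ is subharmonic and equals this upper limit outside a polar set. Thus $u\le\beta'\max\{1-\sigma,0\}$ everywhere, and $u\le-1$ on $K$ outside a polar set. Since $F\ne f$, we have $u=0$ for $1\le\sigma<3$. The extended maximum principle \cite[Section 3.6]{Ra} gives $u\le u_{\beta'}$ on $D\setminus K$, with $u_{\beta'}$ as in \eqref{eq:u}.

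Choose $s_0\in\overline{D}\setminus U$ with $b_K(s_0)>\beta'$. Then $u<0$ at all points of $D$ near $s_0$. If $s_0\in D$, it is a pole of $f$. The value of $q(F^\epsilon-f)$ at $s_0$ is then a non-zero constant, so $u(s_0)\ge0$, a contradiction. Otherwise $\RE s_0=1$. The mean of $u$ on a small circle about $s_0$ is then negative, while $u(s_0)=0$. This contradicts subharmonicity and proves \eqref{eq:ind}.

By Lemma \ref{lem:limit}, the theorem follows whenever the $x_n$ are multiplicatively independent, and in particular for transcendental $\alpha$. Fix $\epsilon$, and suppose that there are infinitely many exceptions $\alpha_j$. We may assume that they are distinct and tend to some $\alpha_0$. A non-trivial relation $\prod_n(n+\alpha)^{m_n}=1$ holds for only finitely many $\alpha$. So each mixed moment of the variables $X(n+\alpha_j)$ eventually equals that of the $Y_n$. By \eqref{eq:ms1}, the random series attached to $\alpha_j$ converge in law in $C(K)$ to $F_{\alpha_0}$. Lemma \ref{lem:limit} and the portmanteau theorem for closed sets give
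\[
\PP(\|F_{\alpha_0}-f\|_K\le\epsilon)\ge\exp(-\epsilon^{-\beta}),
\]
contrary to \eqref{eq:ind}.
\end{proof}

\subsection{Quadratic parameters}
We use the following consequence of the spectral gap; see \cite[Theorem 1.3]{BGS}. There are absolute constants $c_2>0$, $0<\vartheta\le1$ and $q_0$ such that
\begin{equation}\label{eq:sl2}
\#\{g\in\mathrm{SL}_2(\mathbb{Z})\mid\|g\|\le H,\ g\equiv g_0\bmod m\}=\frac{c_2H^2}{|\mathrm{SL}_2(\mathbb{Z}/m\mathbb{Z})|}+O(m^3H^{2-\vartheta})
\end{equation}
for square-free $m$ coprime to $q_0$ and all $g_0\in\mathrm{SL}_2(\mathbb{Z}/m\mathbb{Z})$. Here $\|g\|$ is the Euclidean norm.

\begin{proof}[Proof of Theorem \ref{thm:4}]
Let $\alpha'$ be the conjugate of $\alpha$. If $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb{Z})$ and $\|g\|\le H$, then
\[
(a+c\alpha')(b+d\alpha)=n+\alpha,\qquad n=ab+cd\alpha\alpha'+bc(\alpha+\alpha')\ll H^2.
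\]
Put $P=H^{\vartheta/13}$. There are $\gg P/\log P$ primes in $(P,2P]$ modulo which the minimal polynomial of $\alpha$ has a root. For two distinct such primes $p,q$, the conditions
\[
p\mid\Nm(a+c\alpha'),\qquad q\mid\Nm(b+d\alpha)
\]
hold for a proportion at least $1/((p+1)(q+1))$ of the classes modulo $pq$. By \eqref{eq:sl2}, there are $\gg H^2/(\log H)^2$ such triples $(g,p,q)$. For each of them, all prime factors of $\Nm(n+\alpha)$ are $O(H^2/P)$.

Each $n$ comes from at most $H^{o(1)}$ triples. Indeed, $a+c\alpha'$ generates a divisor of $(n+\alpha)$, an ideal has $O(\log H)$ generators with both conjugates $O(H)$, and $p,q$ divide the norm. Replacing $n$ by $-n-\alpha-\alpha'$ preserves the norm. We therefore obtain a set $\mathcal{N}$ of $H^{2-o(1)}$ integers $0\le n\ll H^2$ such that the ideals $(x_n)$, $n\in\mathcal{N}$, involve only $O(H^2/P)$ prime ideals in total.

We realize the $X(x_n)$ as in \cite[Section 2]{Mi1}. Let $h$ be the class number and $u>1$ the fundamental unit, and let $\varpi_\fp\in[1,u)$ generate $\fp^h$. Write $x_n^h$ as a monomial in $u$ and the $\varpi_\fp$. Replacing these generators by independent uniform variables on the unit circle gives $X(x_n)$, with the correct joint law. For $n\in\mathcal{N}$, the moduli of the exponents add up to $O(\log H)$.

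Let $w$ be the product of the Fej\'er kernels of order $\lceil C\log H\rceil$ in the $O(H^2/P)$ variables that occur for $n\in\mathcal{N}$, with $C$ large. Then
\[
\E[w]=1,\qquad0\le w\le\exp(H^{2+o(1)}/P).
\]
Moreover $\E[wX(x_n)]\ge0$ for all $n$, and $\E[wX(x_n)]\ge1/2$ for $n\in\mathcal{N}$. Hence $\E[w\RE\zeta(\sigma,X)]\ge H^{2-2\sigma-o(1)}$. This is at least $2V$ for a suitable $H$ with $H^2=V^{1/(1-\sigma)+o(1)}$. Since $\zeta(\sigma,X)$ has a finite second moment,
\[
V\le\E\big[w\,|\zeta(\sigma,X)|\,\mathbf{1}_{\RE\zeta(\sigma,X)>V}\big]\ll(\sup w)\,\PP\big(\RE\zeta(\sigma,X)>V\big)^{1/2}.
\]
By Lemma \ref{lem:limit}, the theorem follows with $c_1=\vartheta/27$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} J. Andersson, \emph{On questions of Cassels and Drungilas--Dubickas}, arXiv:1606.02524.
\bibitem{Ba} B. Bagchi, \emph{The statistical behaviour and universality properties of the Riemann zeta-function and other allied Dirichlet series}, Ph.D. thesis, Indian Statistical Institute, 1981.
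\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Generalization of Selberg's $3/16$ theorem and affine sieve}, Acta Math. \textbf{207} (2011), 255--290.
\bibitem{Ca} J. W. S. Cassels, \emph{Footnote to a note of Davenport and Heilbronn}, J. London Math. Soc. \textbf{36} (1961), 177--184.
\bibitem{DD} P. Drungilas and A. Dubickas, \emph{Multiplicative dependence of shifted algebraic numbers}, Colloq. Math. \textbf{96} (2003), 75--81.
\bibitem{Ga} R. Garunk\v{s}tis, \emph{The effective universality theorem for the Riemann zeta function}, Bonner Math. Schriften \textbf{360} (2003).
\bibitem{Go} S. M. Gonek, \emph{Analytic properties of zeta and $L$-functions}, Ph.D. thesis, University of Michigan, 1979.
\bibitem{HSW} W. Heap, A. Sahay and T. D. Wooley, \emph{A paucity problem associated with a shifted integer analogue of the divisor function}, J. Number Theory \textbf{242} (2023), 660--668.
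\bibitem{Iw} H. Iwaniec, \emph{Almost-primes represented by quadratic polynomials}, Invent. Math. \textbf{47} (1978), 171--188.
\bibitem{KV} A. A. Karatsuba and S. M. Voronin, \emph{The Riemann zeta-function}, de Gruyter, 1992.
\bibitem{LLR} Y. Lamzouri, S. Lester and M. Radziwi{\l}{\l}, \emph{An effective universality theorem for the Riemann zeta function}, Comment. Math. Helv. \textbf{93} (2018), 709--736.
\bibitem{LO} R. J. Lemke Oliver, \emph{Almost-primes represented by quadratic polynomials}, Acta Arith. \textbf{151} (2012), 241--261.
\bibitem{Mi1} M. Mine, \emph{A random variable related to the Hurwitz zeta-function with algebraic parameter}, arXiv:2210.15252.
\bibitem{Mi2} M. Mine, \emph{New developments toward the Gonek Conjecture on the Hurwitz zeta-function}, arXiv:2305.01262.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.
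\bibitem{Na} K. Nakai, \emph{Effective hybrid joint universality for Dirichlet $L$-functions and its application}, arXiv:2512.02428.
\bibitem{Note} \emph{A note on the universality of Hurwitz--Lerch zeta functions}, arXiv:1612.00726.
\bibitem{Ra} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.
\bibitem{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008), 467--486.
\bibitem{SS} A. Sourmelidis and J. Steuding, \emph{On the value-distribution of Hurwitz zeta-functions with algebraic parameter}, Constr. Approx. \textbf{55} (2022), 829--860.
\bibitem{Wa} J. L. Walsh, \emph{Interpolation and approximation by rational functions in the complex domain}, Amer. Math. Soc. Colloq. Publ. \textbf{20}, 1935.
\end{thebibliography}

\end{document}
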